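\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\DD}{\mathbb D}
\newcommand{\cO}{\mathcal O}\newcommand{\cE}{\mathcal E}\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}\newcommand{\cK}{\mathcal K}\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}\newcommand{\cW}{\mathcal W}\newcommand{\cA}{\mathcal A}
\newcommand{\fM}{\mathfrak M}\newcommand{\fh}{\mathfrak h}
\newcommand{\vv}{\mathbf v}\newcommand{\sfc}{\mathsf c}\newcommand{\sfs}{\mathsf s}
\newcommand{\wt}{\widetilde}\newcommand{\db}{\bar\partial}
\newcommand{\bwed}{{\textstyle\bigwedge}}
\newcommand{\cEnd}{\mathcal{E}nd}\newcommand{\cExt}{\mathcal{E}xt}
\newcommand{\HK}{hyper-K\"ahler }
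\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SU}{SU}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Defi}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{OG10 as the moduli space of rank five sheaves on a hyper-K\"ahler fourfold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bottini found a stable vector bundle of rank five with ten moduli on every projective \HK manifold of $\mathrm{K3}^{[2]}$-type. For a special fourfold, he conjectured that the component of the moduli space containing it is a smooth variety of type OG10. We prove that for every such fourfold and every generic polarization, the entire Gieseker moduli space is a smooth connected \HK manifold of type OG10. All the sheaves it parametrizes are reflexive, and those which are not locally free have one or two singular points.
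\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}
On a K3 surface, the moduli space of sheaves with a primitive Mukai vector and a generic polarization is smooth and connected. In higher dimension there is no general reason for either property. Markman asked whether O'Grady's tenfold \cite{OG99} can nevertheless be obtained as a moduli space of sheaves on a \HK fourfold.

Using the theory of atomic sheaves \cite{Beck,Mar24}, Bottini found a candidate. Let $X$ be a projective \HK manifold of $\mathrm{K3}^{[2]}$-type, and set
\[
\vv\coloneqq 5\left(1-\frac34\mathsf q_2+\frac9{32}\mathfrak{pt}\right),\qquad \mathsf q_2=\frac{c_2(X)}{30}.
\]
A sheaf with Mukai vector $\vv$ has rank $5$, $c_1=c_3=0$, $c_2=c_2(X)/3$ and $\chi=1$. For an $a(\vv)$-generic polarization $h$ (see Section \ref{sec:generic}), let $\fM(X,h)$ be the moduli scheme of all Gieseker semistable sheaves with Mukai vector $\vv$.

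\begin{Thm}[{Bottini \cite[Theorems 1.1 and 1.3]{Bot22}}]\label{thm:bottini}\leavevmode
\begin{enumerate}
\item For every $(X,h)$ as above, $\fM(X,h)$ contains a slope stable vector bundle $F_0$ such that $\ext^1(F_0,F_0)=10$ and the Yoneda product gives $\bwed^2\Ext^1(F_0,F_0)\cong\Ext^2(F_0,F_0)$.
\item Let $X=M_S(0,H,-1)$, where $(S,H)$ is a very general K3 surface of degree two, and let $h$ be suitable for the Lagrangian fibration. Then the irreducible component containing $F_0$ is birational to a projective \HK manifold of type OG10.
\end{enumerate}
\end{Thm}

He conjectured that the component in (2) is itself a \HK manifold of type OG10 \cite[Section 7.1]{Bot22}, and asked whether its points are all locally free, or all reflexive.

Later work has dealt with other invariants. In \cite{Bot24}, Bottini obtained manifolds of type OG10 as connected components of moduli spaces of torsion sheaves on the variety of lines of a general cubic fourfold, and of bundles of rank $5d^2$ for infinitely many $d$. The latter components are compact and consist of vector bundles, which we will see is impossible in rank five. O'Grady \cite{OG26} found irreducible components of moduli spaces of projective bundles whose normalization is of type $\mathrm{K3}^{[a^2+1]}$. Further components are constructed in \cite{BBMVZ,GL}. These results describe one component, and do not determine whether there are others.

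\subsection{Main results}
We prove the conjecture, for all $(X,h)$ and for the whole moduli space.

\begin{Thm}\label{thm:main}
Let $X$ be a projective \HK manifold of $\mathrm{K3}^{[2]}$-type, let $h$ be any $a(\vv)$-generic polarization, and let $\fM=\fM(X,h)$.
\begin{enumerate}
\item The scheme $\fM$ is a smooth, connected, projective \HK manifold of type OG10.
\item Every $F\in\fM$ is Gieseker stable and reflexive. The group $\Ext^1(F,F)$ has dimension ten, and the Yoneda product gives $\bwed^2\Ext^1(F,F)\cong\Ext^2(F,F)$.
\item Put $\fM_i=\{F:\dim\Hom(F,\cO_X)=i\}$. Then $\fM=\fM_0\sqcup\fM_1\sqcup\fM_2$, and these strata are irreducible of dimensions $10$, $9$ and $7$.
\begin{itemize}
\item The points of $\fM_0$ are slope stable orthogonal vector bundles.
\item The sheaves in $\fM_1$ have two singular points. Those singular at any two given distinct points of $X$ are parametrized by $\PP^1$.
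\item The sheaves in $\fM_2$ have one singular point. Those singular at any given point of $X$ are parametrized by the Lagrangian Grassmannian $\mathrm{LG}(2,4)$.
\end{itemize}
\end{enumerate}
\end{Thm}

Thus Bottini's first question has a negative answer, and the second a positive one. The strata have the same shape as those of O'Grady's resolution \cite{LS}. We keep the genericity assumption of Theorem \ref{thm:bottini}, and make no claim for polarizations on a wall.

The proof has four steps.
\begin{enumerate}
\item On the Hilbert square of a very general K3 surface $S$, we classify the stable reflexive sheaves of rank at most five with $c_1=0$ and $c_2=c_2(X)/3$. Those of rank five are the primitive exterior squares of symplectic bundles with fibres $\Ext^1(G,I_\eta)$, where $G$ is a sheaf on $S$ with Mukai vector $(2,0,-2)$. The others are built from Markman's rank two sheaves \cite{Mar20}.
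\item We bound their first cohomology groups using Addington's autoequivalence \cite{Add}.
\item We carry this information to $X$ along twistor lines. For the singular sheaves we need to control the singularities, for which we use a theorem of Chen and Sun \cite{CS}, and the cohomology of their complement. This gives the stratification, and smoothness outside $\fM_2$.
\item The $4$-form $\Tr(abcd)$ gives smoothness along $\fM_2$, as soon as the main component is birational to a \HK manifold. We propagate this property from the fourfold in Theorem \ref{thm:bottini}(2) using \cite{KLSV}.
\end{enumerate}

\subsection{Structure of the paper}
Section \ref{sec:review} collects background. Steps (1) and (2) occupy Sections \ref{sec:class} and \ref{sec:ext}. Section \ref{sec:twistor} contains the analysis needed for step (3). In Section \ref{sec:moduli} we describe the moduli space and prove Theorem \ref{thm:main}.

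\medskip\noindent\textbf{Notation and conventions.}
On a fourfold, ``stable'' means slope stable unless Gieseker stability is specified. We write $\sfc=c_2(X)/3$. Functors applied to complexes are derived. A torsion-free sheaf is \emph{irreducible} if it has no subsheaf of smaller positive rank. The open set on which the sheaves under discussion are locally free is denoted by $U$.

\section{Review: hyperholomorphic sheaves}\label{sec:review}

\subsection{Twistor transport}\label{sec:transport}
Consider a compact complex fourfold with a \HK metric, possibly a product. Let $B$ be a stable reflexive sheaf with $c_1(B)=0$. By \cite{BS}, $B|_U$ has a unique Hermitian--Yang--Mills (HYM) connection with square integrable curvature. Local sections of $B$ are bounded, and the connection extends smoothly exactly where $B$ is locally free.

By \cite[Theorem 3.19 and its proof]{Ver99} we have
\begin{equation}\label{eq:ineq}
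\int c_2(B)\,(\omega_I^2-\omega_J^2)\geq0,
\end{equation}
and if $c_2(B)$ is $\SU(2)$-invariant then so is the curvature. In that case the connection defines a stable reflexive sheaf $B_t$ for each complex structure $t$ on the twistor line. The singular set does not depend on $t$. It is therefore trianalytic of codimension at least three, hence finite. In particular $c_1,c_2,c_3$ do not depend on $t$. This construction is compatible with tensor operations and with global sections. For vector bundles it gives a homeomorphism of moduli spaces and preserves the dimensions of the Ext groups \cite{Ver96}. Moreover, $\Tr(a\circ b)\in H^2(\cO)$ is a symplectic form on $\Ext^1(B,B)$ for such bundles on an irreducible \HK fourfold \cite{Kob,Ver96}.

\begin{Defi}
For $X$ of $\mathrm{K3}^{[2]}$-type with a K\"ahler class $\omega$, let $\cS(X,\omega)$ be the set of isomorphism classes of $\omega$-stable reflexive sheaves of rank at most five with $c_1=0$ and $c_2=\sfc$.
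\end{Defi}

Two pairs $(X,\omega)$ and $(X',\omega')$ with very general K\"ahler classes are joined by a chain of twistor lines whose meeting points have trivial Picard group. At these points stability does not depend on the K\"ahler class \cite[Theorem 6.14 and Lemma 6.15]{Mar20}. A chain identifies the underlying smooth manifolds and gives a bijection $\cS(X,\omega)\cong\cS(X',\omega')$, which we call \emph{transport}.

\subsection{Generic polarizations}\label{sec:generic}
We have $a(\vv)=625$ by \cite[Section 6.1]{Bot22}. A wall is a hyperplane $\lambda^\perp$ with $\lambda\in\NS(X)$ and $-625\le q(\lambda)<0$, and $h$ is $a(\vv)$-generic if it lies on no wall. Consider torsion-free sheaves of rank at most five with $c_1=0$ and $c_2=\sfc$. By \cite[Section 3]{OG22}, their slope (semi)stability is constant on the chamber of $h$, and a subsheaf of slope zero of a semistable one has $c_1=0$. Slopes with respect to a K\"ahler class $\omega$ are proportional to $q(c_1,\omega)$. So the same statements hold for the open set of K\"ahler classes whose projection to $\NS(X)_{\mathbb R}$ lies in the chamber of $h$.

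\subsection{The null-correlation cone}\label{sec:cone}
Let $(T,\varpi)$ be a symplectic vector space of dimension four. Let $\cN$ be the middle cohomology of the complex
\begin{equation}\label{eq:monad}
\cO\xrightarrow{\ z\ }T\otimes\cO\xrightarrow{\varpi(z,-)}\cO
\end{equation}
on $T$. It is reflexive, and away from the origin it is the pullback of the null-correlation bundle $N$ on $\PP^3$. Every stable rank two bundle on $\PP^3$ with $c_1=0$ and $c_2=1$ arises this way \cite[II.4.3]{OSS}. The bundle $N(1)$ is globally generated.

For $j=1,2$, Bott's theorem shows that $\Sym^jN(k)$ has no $H^0$ for $k<j$, and no $H^2$ or $H^3$ for $k\ge-2$. The only nonzero first cohomology groups are
\begin{equation}\label{eq:bott}
H^1(N(-1))=\C,\qquad H^1(\Sym^2N(-1))=T,\qquad H^1(\Sym^2N)=\bwed^2T/\C\varpi^{-1}.
\end{equation}
Multiplication by linear forms from the second group to the third is the wedge product. Thus on a punctured ball $H^1(\cN)=\C$ and $H^1(\Sym^2\cN)=T\oplus\bwed^2T/\C\varpi^{-1}$. The \emph{leading term} of a class is its image modulo the maximal ideal, that is, its component of degree $-1$.

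\begin{Lem}\label{lem:rigid}
Let $\widehat E$ be a vector bundle on the blow-up of a ball at the origin, whose restriction to the exceptional divisor is $N$. Then its direct image is isomorphic to $\cN$ near the origin.
\end{Lem}

\begin{proof}
We have $H^1(\cEnd(N)(k))=0$ for $k\ge1$. By the theorem on formal functions, the identity of $N$ lifts to a morphism from the pullback of $N$ to $\widehat E$.
\end{proof}

\begin{Lem}\label{lem:amplitude}
Let $K$ be a perfect complex of Tor-amplitude $[-1,1]$ on a fourfold, and let $j$ be the inclusion of the complement $U$ of a finite set. Then $K\cong\tau_{\le1}Rj_*(K|_U)$. So $K$ is determined by $K|_U$, and $H^i(K)=H^i(U,K)$ for $i\le1$.
\end{Lem}

\begin{proof}
The local cohomology of $K$ at a point vanishes in degrees less than three.
\end{proof}

\section{Classification on a very general Hilbert square}\label{sec:class}

Let $S$ be a very general, hence non-projective, K3 surface. Then $\Pic(S)=0$, and the Hodge endomorphisms of $H^2(S,\Q)$ are scalars. Put $X_0=S^{[2]}$. Let $\tau\colon Y\to S\times S$ be the blow-up of the diagonal $\Delta$, with exceptional divisor $e$. Let $\rho\colon Y\to X_0$ be the quotient by the involution $\iota$. We have $\Pic(X_0)=\Z\delta$ with $\rho^*\delta=e$, and $\rho_*\cO=\cO\oplus L$ with $L=\cO(-\delta)$. A sheaf on $X_0$ with $c_1=0$ is stable, for any K\"ahler class, exactly when every subsheaf of smaller positive rank has $c_1=k\delta$ with $k<0$. We write $\cS(X_0)$ without reference to $\omega$.

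The surface $S$ is simply connected, and has no curves and no nontrivial automorphisms. Hence the only irreducible surfaces in $S\times S$ are $\Delta$ and the fibres. The bundles $\Sym^j\Omega_S$ are stable, hence irreducible, so $e$ contains no surface. It follows that every analytic subset of $X_0$ of codimension at least two lies in a finite union of the surfaces $S_p=\{\xi:p\in\xi\}$. The Hodge classes in $H^4(X_0,\Q)$ are spanned by $\sfs=[S_p]$ and $\delta^2$, and
\[
\sfc=8\sfs-\delta^2 .
\]
This class has degree $9$ on $S_p$, and degree $10(\alpha\cdot\beta)$ against the product of two classes coming from $\alpha,\beta\in H^2(S,\Z)$. So it is a primitive integral class. By Riemann--Roch, an irreducible rank two bundle on $S$ has $c_2\ge4$, and it is acyclic if $c_2=4$.

\subsection{Sheaves on the product}
For a sheaf $R$ on $S\times S$, the class $c_2(R)$ is an integral combination of the two fibre classes and $[\Delta]$. Let $m(R)$ be the coefficient of $[\Delta]$. The following gap is what excludes further components of $\fM$.

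\begin{Prop}\label{prop:gap}
Let $R$ be an irreducible reflexive sheaf on $S\times S$ with $m(R)\le1$. Then $R\cong G\boxtimes G'$ for irreducible bundles $G,G'$ on $S$. In particular $m(R)=0$.
\end{Prop}

\begin{proof}
Write $m=m(R)$.

\smallskip\noindent\textbf{Step 1: reduction to a projective surface.}
The sheaf $R$ is stable, and $c_1(R)=c_3(R)=0$. The class $c_2(R)$ is $\SU(2)$-invariant for the square of any \HK metric on $S$. For a very general metric, the twistor line contains a projective surface $S'$ with $\Pic(S')=\Z D_0$. Let $R'$ be the corresponding sheaf on $S'\times S'$, and let $Z$ be a finite set such that $R'$ is locally free outside $Z\times Z$. For $p\notin Z$, the bundle $R'_p=R'|_{S'\times\{p\}}$ has an anti-self-dual connection, so it is polystable.

It is enough to prove that the $R'_p$ are all isomorphic. Indeed, their connections are then gauge equivalent, so the $R_p$ are all isomorphic. Let $G$ be a stable summand of $R_p$, and let $G'=p_{2*}(p_1^*G^\vee\otimes R)$. The evaluation $G\boxtimes G'\to R$ is injective. It is an isomorphism because $R$ is irreducible and $S\times S$ has no divisors. For the rest of the proof we work on $S'$ and drop the primes.

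\smallskip\noindent\textbf{Step 2: theta divisors.}
Choose a smooth curve $D$ of large degree disjoint from $Z$. All the $R_p|_D$ are polystable by \cite[Theorem 7.3.5]{HL}. By boundedness we may assume $H^1(R_p^\vee\otimes R_{p'}(-D))=0$ for all $p,p'\notin Z$, so that isomorphisms over $D$ extend to $S$. We must therefore show that $p\mapsto R_p|_D$ is a constant map to the moduli space of semistable bundles on $D$ with trivial determinant.

Fix a large $k\ge3$. By base point freeness of theta functions \cite{Popa}, every point $W$ of this moduli space satisfies $H^*(W\otimes A)=0$ for some stable bundle $A$ on $D$ of rank $k$ with $\chi(A)=0$. The theta functions attached to these $A$ are sections of an ample line bundle, so they define a finite morphism.

Let $M$ be the moduli space of semistable sheaves on $S$ with Mukai vector $(0,kD,0)$, and let $\pi\colon M\to|kD|=\PP^g$ be the support map. Let $M^0$ be the open set of stable $A$ whose support misses $Z$ and such that $H^*(R_p\otimes A)=0$ for some $p\notin Z$. It contains bundles on $D$. For $A\in M^0$, the object
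\[
A'=Rp_{2*}(R\otimes p_1^*A)[1]
\]
is the cokernel of an injective map of vector bundles of the same rank. By Grothendieck--Riemann--Roch, $v(A')=(0,mkD,0)$. So $m\ge0$, and $A'$ has a support divisor $\Gamma_A\in|mkD|$. Outside $Z$ it consists of the points $p$ with $H^*(R_p\otimes A)\neq0$.

If $m=0$, the theta functions pull back to constants and we are done. Assume $m=1$. We will show that $\Gamma_A$ depends only on $\pi(A)$. This is a contradiction: all the bundles on $D$ lying in $M^0$ would give the same curve $\Gamma$, whereas any $p\in\Gamma\setminus Z$ lies outside $\Gamma_A$ for one of them.

\smallskip\noindent\textbf{Step 3: the map $A\mapsto A'$ is a birational self-map of $M$.}
A flat family $\cA$ of sheaves on $S$ over a smooth base $B$ defines Mukai's $2$-form on $B$. Up to a constant it is the component of $\ch_2(\cA)$ in $H^2(\cO_S)\otimes H^0(\Omega_B^2)$ \cite[Chapter 10]{HL}, so it is additive in exact sequences. By Grothendieck--Riemann--Roch, the form of the family $A'$ is $m=1$ times that of the family $A$. Hence it has rank $2g=k^2D^2+2$.

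After a generically finite base change and shrinking, the family $A'$ has a filtration whose quotients are flat families of stable sheaves. Their classes are $d_iD_0$, with $\sum d_iD_0=kD$. The rank of the $2$-form is then at most $\sum(d_i^2D_0^2+2)$, which is less than $2g$ if there are two or more quotients. So the general $A'$ is stable, and we get a rational map $\varphi\colon M\dashrightarrow M$ preserving the symplectic form. The variety $M$ is irreducible with symplectic singularities \cite{KLS}, so its symplectic volume is finite. Therefore $\varphi$ has degree one.

\smallskip\noindent\textbf{Step 4: $\varphi$ preserves $\pi$.}
Since $k\ge3$, the variety $M$ is locally factorial and smooth in codimension three \cite{KLS}, hence terminal \cite{Nam}. Its canonical class is trivial, so $\varphi$ is an isomorphism in codimension one. By \cite{PR}, $H^2(M,\Z)$ is Hodge isometric to the orthogonal of the Mukai vector, so $\Pic(M)\cong\Z^2$. A rational basis is given by $f=\pi^*\cO(1)$ and the effective divisor $\Theta=\{A:H^0(A)\ne0\}$.

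Take a general pencil in $|kD|$, and a set $\zeta$ of $g-1$ of its base points. All the members of the pencil are integral. The cokernel of $\cO_S\boxtimes\cO_{\PP^1}(-1)\to I_\zeta(kD)\boxtimes\cO_{\PP^1}$ defines a rational curve $\ell\subset M$, and these curves sweep out a divisor. We have $f\cdot\ell=1$. Taking the determinant of cohomology gives $\Theta\cdot\ell=-\chi(\cO_S)=-2$.

Write $\varphi^*f=a\Theta+bf$. This class is movable and not big. Restriction to a general fibre of $\pi$ gives $a\ge0$, and intersection with $\ell$ gives $b\ge2a$. If $a>0$ the class would be in the interior of the effective cone, hence big. So $a=0$, and $b=1$ because $h^0(\varphi^*f)=g+1$. Thus $\pi\circ\varphi$ is the composition of $\pi$ with an automorphism of $\PP^g$, as claimed.
\end{proof}

\subsection{Construction of the sheaves}\label{sec:construction}
Let $\cI$ be the universal ideal sheaf on $S\times X_0$. For a torsion-free sheaf $G$ on $S$ we set
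\[
V_G\coloneqq Rp_{X_0*}R\mathcal{H}om(p_S^*G,\cI)[1].
\]
Its derived fibre at $\eta$ is $\RHom(G,I_\eta)[1]$, so it has Tor-amplitude $[-1,1]$. If $G$ has rank $d$ and $c_2=2d$, then
\begin{equation}\label{eq:chV}
\ch(V_G)=d(1+e^{-\delta})-2d\,\sfs\quad\text{modulo }H^{\ge6}.
\end{equation}

We will often work on $\Omega=(S^0)^{[2]}$, where $S^0$ is the complement in $S$ of a nonempty finite set. The complement of $\Omega$ has codimension two. Put $\fh=H^1(S^0,\cO)$. This space is Hausdorff, as it injects into the cohomology of the punctured balls, and $H^2(S^0,\cO)=0$. So the K\"unneth formula \cite{Kaup} applies to $S^0\times S^0$. Denoting the two pullbacks by indices, it gives
\[
H^1(\Omega,\cO)=\{u_1+u_2: u\in\fh\}\cong\fh,\qquad H^1(\Omega,L)=\{u_1-u_2:u\in\fh\}\cong\fh.
\]
In $\fh\otimes\fh\subset H^2(S^0\times S^0,\cO)$ we have
\begin{equation}\label{eq:cup}
(n_1+n_2)(u_1-u_2)=-(n\otimes u+u\otimes n),\qquad (v_1-v_2)(u_1-u_2)=u\otimes v-v\otimes u.
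\end{equation}
The bundle $L^2$ is the ideal of the Hilbert--Chow divisor, and $u_1+u_2$ restricts to $2u$ on that divisor. Hence
\begin{equation}\label{eq:L2}
H^1(\Omega,L^2)=0.
\end{equation}

Let $H$ be a vector space, and suppose that $G\subset H^\vee\otimes\cO_S$ is an equality over $S^0$ and that $H^0(G)=0$. The sequence $0\to I_\eta\to\cO_S\to\cO_\eta\to0$ gives an extension
\begin{equation}\label{eq:VOmega}
0\to H\otimes L\to V_G\to\Ext^1(G,\cO_S)\otimes\cO\to0\qquad\text{on }\Omega.
\end{equation}
Up to a nonzero constant, its class is the restriction map $\Ext^1(G,\cO_S)\to H\otimes\fh$, which is injective.

\subsubsection*{Ranks three and four}
For $\xi\in X_0$ put $K_\xi=V_{I_\xi}$ and $E_\xi=\cH^0(K_\xi)$. This is the sheaf studied in \cite{Mar20,MM}. Away from $\xi$, the complex $K_\xi$ is a rank two bundle with determinant $L$. Its minimal model at $\xi$ has linear part \eqref{eq:monad}, with $T=\Ext^1(I_\xi,I_\xi)$. So $E_\xi\cong\cN$ near $\xi$, by Lemma \ref{lem:rigid}. Define
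\[
A_\xi=\cEnd_0(E_\xi),\qquad B_{\xi\eta}=(E_\xi\otimes E_\eta\otimes L^{-1})^{\vee\vee}\quad(\xi\neq\eta).
\]

\begin{Lem}
The sheaves $A_\xi$ and $B_{\xi\eta}$ belong to $\cS(X_0)$.
\end{Lem}

\begin{proof}
The Chern classes follow from \eqref{eq:chV}. By \eqref{eq:VOmega}, $E_\xi|_\Omega$ is a non-split extension of $\cO$ by $L$. It therefore receives no nonzero map from $\cO(k\delta)$ with $k\ge0$, and $E_\xi$ is stable. Hence $A_\xi$ and $B_{\xi\eta}$ are polystable. If $A_\xi$ were decomposable it would have a summand $\cO$, but $E_\xi$ is simple. On $U$ we have
\begin{equation}\label{eq:EndB}
\cEnd(B_{\xi\eta})=\cO\oplus A_\xi\oplus A_\eta\oplus(A_\xi\otimes A_\eta).
\end{equation}
The stable self-dual sheaves $A_\xi$ and $A_\eta$ have different singular points, so $B_{\xi\eta}$ is simple.
\end{proof}

\subsubsection*{Rank five}
A torsion-free sheaf $G$ on $S$ of rank two with $c_2=4$ is Gieseker stable when it contains no $I_\zeta$ with $\zeta$ of length at most two. Let $\mathcal G$ be the set of these sheaves. For $G\in\mathcal G$ there are no maps between $G$ and $I_\eta$ in either direction, so $V_G$ is a vector bundle of rank four.

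\begin{Lem}\label{lem:FG}
If $G\in\mathcal G$ is locally free, then $\bwed^2V_G\otimes L^{-1}\cong\cO\oplus F_G$ with $F_G\in\cS(X_0)$ self-dual.
\end{Lem}

\begin{proof}
The bundle $G$ is irreducible, symplectic and acyclic, so $V_G=\rho_*\tau^*p_1^*G$. Its symplectic form gives a surjection $\bwed^2V_G\to\rho_*\cO=\cO\oplus L$. The second component is a nondegenerate form, by duality for $\rho$. This gives the splitting, with $F_G$ self-dual, and a surjection $F_G\to L^{-1}$. The kernel $R$ of this surjection pulls back to $G\boxtimes G$ off the diagonal, so it is irreducible. Dually, $F_G$ has a subbundle $L$ with irreducible quotient. Thus $L$ and $R$ are the only proper saturated subsheaves, and both have $c_1=-\delta$. The Chern classes follow from \eqref{eq:chV}.
\end{proof}

\subsection{The classification}
\begin{Thm}\label{thm:class}
Let $B\in\cS(X_0)$. Then $B\cong A_\xi$, or $B\cong B_{\xi\eta}$, or $B$ is a vector bundle of rank five with $\bwed^2V_G\otimes L^{-1}\cong\cO\oplus B$ for some $G\in\mathcal G$. In the last case, $G$ can be chosen either locally free or in an exact sequence
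\begin{equation}\label{eq:Gprime}
0\to H\otimes\cO_S\to G'\to G\to0,
\end{equation}
where $G'$ is a symplectic vector bundle and $\dim H=\operatorname{rk}G$.
\end{Thm}

For a reflexive sheaf $R$ on $X_0$, write $c_1(R)=k\delta$ and $\ch_2(R)=-a\sfs+\frac b2\delta^2$. Let $\wt R=(\tau_*\rho^*R)^{\vee\vee}$, an $\iota$-equivariant sheaf on $S\times S$. Near a general point of $e$, let $t$ be an anti-invariant equation of $e$. There is a basis $v_i$ of $\tau^*\wt R$ consisting of eigenvectors for $\iota$, and there are integers $n_i$, such that the $t^{-n_i}v_i$ form a basis of $\rho^*R$. Then $k=\sum n_i$. Since $\iota$ acts trivially on $\rho^*R|_e$, the number of odd $n_i$ is the rank of the $(-1)$-eigensheaf of $\wt R|_\Delta$.

\begin{Lem}\label{lem:local}
We have $b\ge2m(\wt R)+\sum|n_i|$.
\end{Lem}

\begin{proof}
Let $l(R)$ be the sum of the generic lengths along $\Delta$ of $\wt R/\tau_*\rho^*R$ and $R^1\tau_*\rho^*R$. Grothendieck--Riemann--Roch for $\tau$ gives $b/2-m(\wt R)=l(R)+k/2$. Adding the same formula for $R^\vee$, we get $b=2m(\wt R)+l(R)+l(R^\vee)$.

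Generically along $\Delta$, the Fitting ideal of $\wt R/\tau_*\rho^*R$ contains $I_\Delta^{l(R)}$. The sections of $\tau_*\rho^*R$ pull back to sections of $\rho^*R\cap\tau^*\wt R$. So this intersection has colength at most $l(R)$ in $\tau^*\wt R$ along $e$, that is, $\sum_{n_i<0}|n_i|\le l(R)$. Dually, $\sum_{n_i>0}n_i\le l(R^\vee)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
Let $r$ be the rank of $B$. Filter $B$ with irreducible quotients, and call their reflexive hulls the factors. Passing to a reflexive hull changes $\ch_2$ by a nonnegative multiple of $\sfs$. So the invariants of the factors satisfy
\[
\sum k=0,\qquad\sum b=2,\qquad\sum a\le8.
\]
For a factor $R$, the sheaf $\wt R$ is either irreducible, or of the form $R_1\oplus\iota^*R_1$ with $R_1$ irreducible and $\iota^*R_1\not\cong R_1$. By Proposition \ref{prop:gap} and Lemma \ref{lem:local}, each $b$ is nonnegative. So each $b$ is at most two, and $m(\wt R)\le1$. We apply Proposition \ref{prop:gap} again and use $r\le5$. Either $R$ is a line bundle, with $a=0$ and $b=k^2$, or $\wt R$ is
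\[
(G\boxtimes\cO)\oplus(\cO\boxtimes G)\qquad\text{or}\qquad G\boxtimes G,
\]
with $G$ irreducible of rank two.

\smallskip\noindent\textbf{Case 1.} Some $\wt R$ is $(G\boxtimes\cO)\oplus(\cO\boxtimes G)$. Then $c_2(G)=a\le8$. The $(-1)$-eigensheaf is $G$, so two of the $n_i$ are $\pm1$, the others vanish, and $b=2$. Any other factor is $\cO$, so $k=0$ and $(n_i)=(1,-1,0,0)$. The image of $\rho^*R\cap\tau^*\wt R$ in $\tau^*\wt R|_e$ then meets the $(-1)$-eigensheaf $\tau^*G$ in a subsheaf of rank one. This gives a nonzero map $\Sym^j\Omega_S\to G$ for some $j$. So $G\cong\Omega_S$, which has $c_2=24$. This case does not occur.

\smallskip\noindent\textbf{Case 2.} Some $\wt R$ is $G\boxtimes G$. Then $2c_2(G)=a\le8$, so $G\in\mathcal G$. The $(-1)$-eigensheaf has rank at most two, so it is $\bwed^2G$, and $(n_i)=(\pm1,0,0,0)$. These conditions determine $R$: it is the vector bundle $R_G=(\rho_*\tau^*(G\boxtimes G))^\iota$, with $k=-1$, or its dual. There is one more factor, which is $L^{-1}$ or $L$ respectively.

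By stability, $B$ or $B^\vee$ is a non-split extension of $R_G^\vee$ by $L$. This holds outside codimension three because $a=8$, and hence everywhere. As $G$ is acyclic,
\[
\Ext^1(R_G^\vee,L)\subset H^1\big((G\boxtimes G)\otimes I_\Delta\big)=H^0(G\otimes G)=\C.
\]
So $G$ determines $B$ up to duality. This applies also to the self-dual bundle $F_G$, and therefore $B\cong F_G$.

\smallskip\noindent\textbf{Case 3.} All the factors are line bundles. Then $\sum k^2=2$, and by stability they occur in the order $L,\cO,\dots,\cO,L^{-1}$. On a suitable $\Omega$ the filtration is by subbundles. Let $Q$ be its middle part, an iterated extension of $r-2\le3$ copies of $\cO_\Omega$. By stability there are no nonzero maps between $B|_\Omega$ and $\cO_\Omega$ in either direction. By \eqref{eq:L2} we have $r\ge3$.

We claim that $Q$ is trivial. Otherwise it has a subbundle or a quotient which is a non-split self-extension of $\cO$, with class $n\neq0$. Replacing $B$ by $B^\vee$, assume it is a quotient. Push the extension of $L^{-1}$ by $Q$ forward to the last quotient $\cO$. Its class $u\in\fh$ is nonzero by stability. Since it lifts to the self-extension, its product with $n$ vanishes. This contradicts \eqref{eq:cup}.

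So $Q=W\otimes\cO$. The extensions of $L^{-1}$ by $Q$ and of $Q$ by $L$ have classes $u\in W\otimes\fh$ and $v\in W^\vee\otimes\fh$. By stability, the maps $u\colon W^\vee\to\fh$ and $v\colon W\to\fh$ are injective. Their Yoneda product vanishes, so by \eqref{eq:cup} their contraction in $\fh\otimes\fh$ is symmetric. Hence $v$ corresponds to $u$ under a nondegenerate symmetric form on $W$. By \eqref{eq:L2}, the pair $(u,v)$ determines $B|_\Omega$.

Let $H$ be a symplectic plane, and embed $W$ isometrically in $\Sym^2H$. If $r\le4$, choose the image inside the diagonal matrices. Regard $u$ as an element of $\Sym^2H\otimes\fh$. It defines extensions
\[
0\to H\otimes L\to V\to H^\vee\otimes\cO\to0\ \text{ on }\Omega,\qquad 0\to H\otimes\cO\to G'\to H^\vee\otimes\cO\to0\ \text{ on }S^0,
\]
and $G'$ is symplectic. The bundle $\bwed^2V\otimes L^{-1}$ has graded pieces $L$, $(\C\oplus\Sym^2H)\otimes\cO$ and $L^{-1}$. Its extension classes are $u$ and $v$, up to nonzero constants. Therefore
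\begin{equation}\label{eq:wedge}
\bwed^2V\otimes L^{-1}\cong B\oplus\cO^{6-r}\qquad\text{on }\Omega.
\end{equation}

Pull this back to $S^0\times\{p\}$ for a general $p$. We see that $\bwed^2G'$ extends to a vector bundle on $S$ with $c_2=8$, and its quadratic form extends by Hartogs' theorem. Punctured balls are simply connected, so the spinor bundle $G'$ is trivial near each puncture. It thus extends to a symplectic bundle on $S$. Since $c_2(\bwed^2G')=2c_2(G')$, we have $c_2(G')=4$. Define $G\subset H^\vee\otimes\cO_S$ by \eqref{eq:Gprime}. It has colength four.

The saturated rank one subsheaves of $G$ are the sheaves $I_\zeta=G\cap(\lambda\otimes\cO_S)$, for $0\ne\lambda\in H^\vee$. The contraction $u(\lambda,-)\colon H^\vee\to\fh$ is nonzero because $W$ is nondegenerate. It factors through $\Ext^1(I_\zeta,\cO_S)$, so
\begin{equation}\label{eq:length}
\operatorname{length}\zeta\ge1+\operatorname{rk}u(\lambda,-)\ge2.
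\end{equation}
In particular $H^0(G)=0$, so $\ext^1(G,\cO_S)=2$, and the injective map $H^\vee\to\Ext^1(G,\cO_S)$ is bijective. By \eqref{eq:VOmega}, $V\cong V_G|_\Omega$.

If $r=5$, each $u(\lambda,-)$ has rank two, so $G\in\mathcal G$ by \eqref{eq:length}. If $r\le4$, then $u$ is diagonal, so $G=I_\xi\oplus I_\eta$ with $\xi,\eta\in X_0$. In both cases we extend \eqref{eq:wedge} to $X_0$ by reflexivity and apply the Krull--Schmidt theorem.
\end{proof}

\begin{Cor}\label{cor:connected}
The moduli space of the rank five bundles in $\cS(X_0)$ is connected and not compact.
\end{Cor}

\begin{proof}
The locally free members of $\mathcal G$ are the irreducible $\SU(2)$-instantons of charge four. Rotating to a projective K3 surface of Picard rank one identifies their moduli space with a Zariski open subset of O'Grady's irreducible moduli space \cite{OG99,KLS}. So they form a connected family.

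Suppose that $G\in\mathcal G$ is not locally free. Then $c_2(G^{\vee\vee})<4$, so $G^{\vee\vee}$ is an extension of some $I_\zeta$ by $\cO_S$. Stability of $G$ forces $\zeta$ to have length at most one, and so $G^{\vee\vee}=\cO_S^2$. The space of length four quotients of $\cO_S^2$ has dimension $12$ \cite[Theorem 6.A.1]{HL}, so these $G$ depend on at most nine parameters. The deformation space of $G$ is smooth of dimension ten, and stability is open. Hence $G$ is a limit of locally free $G_t\in\mathcal G$.

If $\bwed^2V_G\otimes L^{-1}\cong\cO\oplus B$ with $B$ stable, then $h^0(\bwed^2V_{G_t}\otimes L^{-1})$ is constantly one near $G$. Dividing by the section exhibits $B$ as a limit of the $F_{G_t}$. This proves connectedness.

If the moduli space were compact, the condition that $\Hom(B,\bwed^2V_G\otimes L^{-1})\ne0$ for one of its points $B$ would be closed in families of sheaves $G$. It would then hold for all $G\in\mathcal G$. For disjoint reduced $\xi,\eta$, the sheaf $I_\xi\oplus I_\eta$ is a limit of kernels of general maps $\cO_S^2\to\cO_{\xi\cup\eta}$, and these lie in $\mathcal G$. We would get a nonzero map $B\to\bwed^2(K_\xi\oplus K_\eta)\otimes L^{-1}$. The target has Tor-amplitude $[-2,2]$, so the map is nonzero on $U$. There the target is $\cO^2\oplus B_{\xi\eta}$, which contradicts stability.
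\end{proof}

\section{Ext groups}\label{sec:ext}
We stay on $X_0$, and prove the following bounds.

\begin{Prop}\label{prop:ext}\leavevmode
\begin{enumerate}
\item If $F\in\cS(X_0)$ has rank five, then $\ext^1(F,F)\le10$.
\item We have $h^1(U,\cEnd B_{\xi\eta})\le8$. At each of the points $\xi$ and $\eta$, the leading term is an isomorphism $H^1(U,B_{\xi\eta})\to\C^2$.
\item We have $h^1(U,A_\xi)\le5$, and the leading term $H^1(U,A_\xi)\to T$ is surjective.
\end{enumerate}
\end{Prop}

\subsection{Two fully faithful functors}
For an equivariant complex $J$ on $S\times S$, let $\Psi(J)$ be the anti-invariant part of $\rho_*\tau^*J$. Let $\cK$ be the complex on $X_0\times X_0$ with fibres $\RHom(I_\xi,I_\eta)[1]$. Its cohomology sheaves are $\cH^1(\cK)=\cO_{\Delta_{X_0}}$ and a reflexive sheaf $\cE=\cH^0(\cK)$ of projective dimension two. Let $\Phi$ be the integral functor with kernel $\cE[2]$.

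For a projective K3 surface, $\Psi$ is an equivalence \cite[Section 2]{Krug}. So is $\Phi$: it is the cone of the counit of $\Phi_\cI\colon D^b(S)\to D^b(X_0)$, and $\Phi_\cI$ is spherical \cite{Add}. Full faithfulness amounts to the unit of adjunction being an isomorphism of kernels. This holds outside a closed analytic subset in any family, so both functors are fully faithful for our very general $S$.

We will need that
\begin{equation}\label{eq:PhiO}
\Phi(\cO)\cong L[2].
\end{equation}
Indeed $Rp_{S*}\cI=\cO_S[-4]$, so the right adjoint of $\Phi_\cI$ sends $\cO$ to $\cO_S[2]$. The defining sequence of $\cI$ gives a triangle $L[1]\to\Phi_\cI(\cO_S[2])\to\cO$. By adjunction the second arrow is a nonzero multiple of the counit.

\begin{Lem}\label{lem:kernel}
Let $\cW\subset X_0\times X_0$ be the reduced locus where $\xi\cap\eta\ne\emptyset$. There is an exact sequence
\[
0\to\cO\boxtimes L\to\cE\to I_\cW\otimes(L^{-1}\boxtimes\cO)\to0.
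\]
Applying $\Psi$ to the family $I_\eta\boxtimes I_\eta$, with its natural linearization, gives $I_\cW\otimes(L\boxtimes\cO)$.
\end{Lem}

\begin{proof}
Off $\cW$ the sequence is \eqref{eq:VOmega} in families. As $\cW$ is irreducible of codimension two, the first map extends, and its cokernel is a twisted ideal sheaf of projective dimension at most two. Off the diagonal, this is the ideal of the zero scheme of a section of a rank two bundle. By \eqref{eq:chV} we have $c_2(E_\xi\otimes L^{-1})=2\sfs$. So the zero scheme has multiplicity one along $\cW$, and it is reduced off the diagonal. The ideal has depth at least two along the diagonal, so it equals $I_\cW$.

On $Y\times X_0$, the pullback of the family $I_\eta\boxtimes I_\eta$ is the derived tensor product of the ideals of two Cohen--Macaulay subspaces of codimension two. They meet in codimension three. By the acyclicity lemma, the product is a torsion-free sheaf of projective dimension at most two. So we are comparing two twisted ideal sheaves of projective dimension at most two, and we may ignore subsets of codimension four.

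We may thus assume that $\xi\ne\eta$ and that one of them is reduced. If $\xi$ is reduced the claim is clear. Otherwise, use the relevant point of $\eta$ as the origin of local coordinates on $S$. There are coordinates on $Y$ in which the two ideals are $(x+t,y)$ and $(x-t,y)$, and $\iota$ changes only the sign of $t$. The anti-invariant part of their product is $t\cdot(x^2-t^2,y)$, as required.
\end{proof}

Put $P(J)=\Phi(\Psi(J)^\vee\otimes L^2)$ and $C=\RHom(\Psi(J),L^2)$. Then $P$ is contravariant and fully faithful. By duality for $\rho$, the complex $C$ is the anti-invariant part of $\RHom(J,I_\Delta)$. Write $C^i$ for its cohomology groups. From \eqref{eq:PhiO} and Serre duality we get
\begin{equation}\label{eq:PL}
\Ext^i(L,P(J))=C^{i+2},\qquad\Ext^i(P(J),L)=(C^{6-i})^\vee.
\end{equation}
Lemma \ref{lem:kernel} and the full faithfulness of $\Psi$ give a triangle
\begin{equation}\label{eq:triangle}
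C[2]\otimes L\to P(J)\to\Xi(J),
\end{equation}
where $\Xi(J)$ is the invariant part of the relative $\RHom(J,I_\eta\boxtimes I_\eta)[2]$. We use it in two cases.
\begin{itemize}
\item If $J=(G_1\boxtimes G_2)\oplus(G_2\boxtimes G_1)$, then $\Xi(J)=V_{G_1}\otimes V_{G_2}$ and $C=\RHom(G_1\boxtimes G_2,I_\Delta)$.
\item If $J=G\boxtimes G$, then $\Xi(J)=\bwed^2V_G$ and $C$ is a summand of $\RHom(G\boxtimes G,I_\Delta)$.
\end{itemize}

\begin{Lem}\label{lem:selfdual}
Let $G$ be $I_\xi$, or a sheaf as in the last case of Theorem \ref{thm:class}. Then for every $G_1$ we have $\RHom(G_1\boxtimes G,I_\Delta)\cong\RHom(G_1,G)[-1]$.
\end{Lem}

\begin{proof}
The left side is $\RHom(G_1,\DD G)[-1]$, where $\DD G$ is the cone of $\RHom(G,\cO_S)\otimes\cO_S\to G^\vee$. We show that $\DD G\cong G$. This is clear if $G$ is locally free, since it is then acyclic. Otherwise we have a sequence \eqref{eq:Gprime}; for $I_\xi$ it is given by the Serre construction. Then $H^0(G')=H$ and $H^2(G')=H^\vee$, and $H^1(G')=0$ by Riemann--Roch. So $\DD G'$ has cohomology $G$ in degree zero and $H^\vee\otimes\cO_S$ in degree one. The latter maps isomorphically to the cohomology of $\DD(H\otimes\cO_S)=H^\vee\otimes\cO_S[-1]$.
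\end{proof}

\subsection{Proof of Proposition \ref{prop:ext}}
(1) Take $J=G\boxtimes G$ and $P=P(J)$, so that $\Xi(J)=L\oplus(F\otimes L)$. By Lemma \ref{lem:selfdual}, $C$ lives in degrees $1,2,3$, and $C^1,C^3$ have dimension at most one. By \eqref{eq:PL}, $\Ext^i(P,L)=0$ for $i\le2$.

Consider the connecting map $L\oplus(F\otimes L)\to C^3\otimes L$ of \eqref{eq:triangle}. It vanishes on $F\otimes L$ by stability. It is nonzero on $L$, since otherwise $\Ext^{-1}(P,L)$ or $\Hom(P,L)$ would be nonzero. We obtain a triangle $P'\to P\to F\otimes L$, where $P'$ has cohomology $C^1\otimes L$ in degree $-1$ and $C^2\otimes L$ in degree $0$. As $\Hom(P',F\otimes L)=0$,
\[
\ext^1(F,F)\le\ext^1(P,F\otimes L)\le\ext^1(P,P)+\ext^2(P,P')\le10+1.
\]
The space $\Ext^1(F,F)$ is symplectic, so its dimension is at most ten.

\smallskip
(2) Take $G_1=I_\xi$ and $G_2=I_\eta$, so that $\Xi=K_\xi\otimes K_\eta$. By \eqref{eq:PL} and \eqref{eq:triangle},
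\begin{equation}\label{eq:h1}
h^1(K_\xi\otimes K_\eta\otimes L^{-1})\le\dim C^2+\dim C^3.
\end{equation}
For $\xi\ne\eta$ we have $C=\C^2[-2]$, so $h^1(U,B_{\xi\eta})\le2$ by Lemma \ref{lem:amplitude}. The triangle reads $L^{\oplus2}\to P\to\Xi$. Since $\Hom(L,\Xi)=0$ and $\Ext^2(P,L)=0$, we get
\[
\ext^1(\Xi,\Xi)\le\ext^1(P,\Xi)\le\ext^1(P,P)=8.
\]
By Lemma \ref{lem:amplitude}, $K_\xi^\vee\cong K_\xi\otimes L^{-1}$. Hence
\[
(\cO\oplus\Sym^2K_\xi\otimes L^{-1})\otimes(\cO\oplus\Sym^2K_\eta\otimes L^{-1})
\]
is a direct summand of $\Xi^\vee\otimes\Xi$. It has Tor-amplitude $[-1,1]$ and restricts to $\cEnd B_{\xi\eta}$ on $U$. This gives the first bound.

A non-split extension $0\to I_\eta\to G\to I_\xi\to0$ gives a triangle $K_\xi\to V_G\to K_\eta$, and so a class in $H^1(U,B_{\xi\eta})$. If its leading term at $\xi$ vanished, Lemma \ref{lem:amplitude} would give $V_G\cong K_\xi\oplus K_\eta$ near $\xi$. Taking derived fibres, we would get $\Hom(I_\xi,G)\ne0$, which is false. At $\eta$ we use $\Hom(G,I_\eta)=0$ in the same way. Since $\ext^1(I_\xi,I_\eta)=2$, both leading term maps are isomorphisms.

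\smallskip
(3) For $\xi=\eta$, the right side of \eqref{eq:h1} is $4+1$. We apply Lemma \ref{lem:amplitude} to the summand $\Sym^2K_\xi\otimes L^{-1}$ to get the bound.

A non-split self-extension $G$ of $I_\xi$ gives a class in $H^1(U,\cEnd E_\xi)=H^1(U,A_\xi)$. Suppose its leading term vanishes. The degree zero part in \eqref{eq:bott} parametrizes the first order variations of $\varpi$ in \eqref{eq:monad}. By Lemma \ref{lem:amplitude}, $V_G$ is locally the self-extension of \eqref{eq:monad} given by such a variation. So $\cH^1(V_G)=\cO_\xi^{\oplus2}$, which contradicts $\dim\Hom(I_\xi,G)=1$. Since $\ext^1(I_\xi,I_\xi)=4$, the leading term map is surjective.\qed

\section{Singular sheaves along twistor lines}\label{sec:twistor}
Fix a chain of twistor lines starting at $X_0$. We denote the transported sheaves by $A_x$ and $B_{xy}$, according to their singular points. The HYM connection of $A_x$ is an $\mathrm{SO}(3)$-connection. On a ball or a punctured ball it lifts to an $\SU(2)$-connection, which defines a reflexive sheaf $E_x$ on the ball \cite{BS}. By uniqueness of HYM connections, $B_{xy}$ is locally $E_x\otimes E_y$ on $U$, with the product connection, all along the chain. In particular \eqref{eq:EndB} continues to hold.

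\subsection{The singularities}
\begin{Lem}\label{lem:germ}
At every point of the chain, $E_x\cong\cN$ near $x$. The rescalings of its connection at $x$ converge smoothly, up to gauge and away from the origin, to the pullback of the HYM connection of $N$.
\end{Lem}

\begin{proof}
We recall the main results of \cite{CS0,CS}. A reflexive sheaf on a ball has an \emph{optimal extension}. This is a reflexive extension $\widehat E$ across the exceptional divisor $D$ of the blow-up of the origin, such that the Harder--Narasimhan slopes of $\widehat E|_D$ differ by less than one. Let $\mathrm{Gr}$ be the graded sheaf of the Harder--Narasimhan--Seshadri filtration of $\widehat E|_D$. A HYM connection with square integrable curvature has a unique tangent cone, which is the cone over $\mathrm{Gr}^{\vee\vee}$. Its bubbling cycle is the cone over the codimension two support cycle of $\mathrm{Gr}^{\vee\vee}/\mathrm{Gr}$. The convergence is smooth away from the bubbling set and the singularities of the cone.

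Assume that $E_x\cong\cN$ for one complex structure on a twistor line. The pullback of $N$ is an optimal extension, which gives the smooth convergence. The curvature of the limit is $\SU(2)$-invariant and is killed by the radial vector field, so it is killed by all vectors tangent to the quaternionic lines through the origin. The limit therefore descends to an irreducible $\SU(2)$-connection of charge one on $\mathbb{HP}^1$. For every other complex structure $t$ on the line, it is the cone over a stable bundle on $\PP^3$ with $c_1=0$ and $c_2=1$. This is again a null-correlation bundle $N$.

Convergence of connections does not involve the complex structure, so there is no bubbling for $t$. Hence, after twisting by a multiple of $D$, an optimal extension for $t$ satisfies $\widehat E|_D\subset N$ with finite cokernel. Let $M$ be its stalk at a point of $D$, and let $z$ be an equation of $D$. Then $H^2_{\mathfrak m}(M/zM)=0$, so $z$ acts surjectively on $H^2_{\mathfrak m}(M)$. This module has finite length because $M$ is reflexive, so it vanishes. It follows that $H^1_{\mathfrak m}(M/zM)=0$, that is, $\widehat E|_D=N$. We conclude by Lemma \ref{lem:rigid} and induction along the chain.
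\end{proof}

Let $r$ be the distance to the singular set. By the smooth convergence, interior elliptic estimates hold uniformly on the rescaled annuli around $x$.

\begin{Lem}\label{lem:growth}
For $j=1,2$, the pullback to the punctured ball of a class in $H^q(\PP^3,\Sym^jN(k))$ has a Dolbeault representative $\beta$ with $|\beta|+r|\nabla\beta|=O(r^{k-q-1/4})$ for the HYM metric of $E_x$.
\end{Lem}

\begin{proof}
Consider a holomorphic section of the cone on the punctured unit ball, bounded by one. Its limits at the origin along lines form a section of $N$, so they vanish. By the Schwarz lemma the section is bounded by $r$.

Now let $s$ be a holomorphic section of $E_x$. Its norm is bounded and subharmonic. By rescaling and compactness, for any $\varepsilon>0$ and all small $r$, the supremum of $|s|$ on the ball of radius $r/2$ is at most $2^{-1+\varepsilon}$ times its supremum on the ball of radius $r$. Hence $|s|+r|\nabla s|=O(r^{1-\varepsilon})$.

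Since $N(1)$ is globally generated, the pullback of a smooth form on $\PP^3$ is a finite sum of products of $j$ such sections with scalar forms. These scalar forms are homogeneous, of norm $O(r^{k-j-q})$.
\end{proof}

\subsection{Harmonic forms}
The next result adapts Verbitsky's argument for vector bundles \cite{Ver96} to the open set $U$. A related invariance statement for rigid reflexive sheaves is proved in \cite{MMV}.

\begin{Prop}\label{prop:harmonic}
Let $W$ be one of the orthogonal bundles $A_x$, $B_{xy}$, $A_x\otimes A_y$ on $U$, with $x\ne y$. The dimension of $H^1(U,W)$ is constant along the chain, and so is the rank of the leading term map at each singular point. The skew-symmetric pairing
\[
H^1(U,W)\times H^1(U,W)\to H^2(U,\cO)=H^2(X,\cO)
\]
is nondegenerate.
\end{Prop}

\begin{proof}
Fix one twistor line. For a complex structure $t$ on it, let $\mathsf H_t$ be the space of $W$-valued $(0,1)$-forms $\alpha$ on $U$ with $\Delta_{\db}\alpha=0$ and $|\alpha|=O(r^{-5/2})$.

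The metric is Ricci-flat and the connection is HYM. So on $(0,1)$-forms $2\Delta_{\db}=\nabla^*\nabla+2\mathsf F$, where $\mathsf F$ is the contraction of the curvature with a $1$-form. The right side is defined on all $1$-forms. It commutes with the unit quaternions because the curvature is invariant. Thus the spaces $\mathsf H_t$ are identified with each other by pointwise isometries. We show that $\mathsf H_t\cong H^1(U,W)$, and that the vanishing of a leading term is a growth condition.

\smallskip\noindent\emph{The forms are closed.}
Let $\chi$ be a cutoff function equal to $0$ for $r<\epsilon$ and to $1$ for $r>2\epsilon$. For $\alpha\in\mathsf H_t$, integration by parts gives
\[
\|(\db+\db^*)(\chi\alpha)\|^2\le C\int|d\chi|^2|\alpha|^2=O(\epsilon).
\]
So $\db\alpha=0$, and we have a map $\mathsf H_t\to H^1(U,W)$.

\smallskip\noindent\emph{Injectivity and the pairing.}
For $\alpha,\beta\in\mathsf H_t$, the scalar form $\langle\alpha\wedge\beta\rangle$ is $O(r^{-5})$. It is therefore a $\db$-closed current on $X$, and it represents the product $[\alpha][\beta]$. The bundle $W$ has a parallel real structure. Take $\beta=J\bar\alpha\in\mathsf H_t$, where $J$ is a complex structure anticommuting with $t$. If $\sigma$ is the holomorphic symplectic form, then $\langle\alpha\wedge\beta\rangle\wedge\sigma^2\wedge\bar\sigma$ is a nonzero constant times $|\alpha|^2\,\mathrm{vol}$. So $[\alpha][\beta]\ne0$ whenever $\alpha\ne0$.

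\smallskip\noindent\emph{Surjectivity.}
By \eqref{eq:bott} and Lemma \ref{lem:growth}, every class has a representative $\alpha_0$ with $|\alpha_0|+r|\nabla\alpha_0|=O(r^{-\gamma-1})$ near each singular point. Here $\gamma=3/2$, and we can take $\gamma=1/2$ at a point where the leading term vanishes.

The completion of the compactly supported sections in $W^{1,2}$ embeds compactly in $L^2$, by the Kato and Sobolev inequalities. On it $\|\db s\|^2=\frac12\|\nabla s\|^2$, and $W$ has no parallel sections. So we can solve $\db^*\db s=\db^*\alpha_0$ in this completion.

For the positive Laplacian, Kato's inequality gives $\Delta|s|\le Cr^{-\gamma-2}$. This holds weakly across the singular point, which has capacity zero. In real dimension eight, $r^{-\gamma}\in W^{1,2}$ and $\Delta r^{-\gamma}\sim\gamma(6-\gamma)r^{-\gamma-2}$. The maximum principle gives $|s|=O(r^{-\gamma})$, and the elliptic estimates give $|\nabla s|=O(r^{-\gamma-1})$. So $\alpha=\alpha_0-\db s$ lies in $\mathsf H_t$. It is $O(r^{-3/2})$ near any point where the leading term vanishes.

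\smallskip\noindent\emph{Leading terms.}
Conversely, suppose $|\alpha|=O(r^{-3/2})$ near $x$. Let $\beta$ represent a class of $H^2(\PP^3,\Sym^jN(-3))$ in one of the local summands of $W$, as in Lemma \ref{lem:growth}. The integral of $\langle\alpha\wedge\beta\rangle\wedge dz_1\wedge\dots\wedge dz_4$ over a small sphere does not depend on the radius. Up to a nonzero constant, it is the Serre pairing of $\beta$ with the leading term. It is $O(r^{7-3/2-21/4})=O(r^{1/4})$, so the leading term vanishes.
\end{proof}

\begin{Cor}\label{cor:transport}
The following hold at every point of the chain.
\begin{enumerate}
\item The leading terms $H^1(U,A_x)\to T$ and $H^1(U,B_{xy})\to\C^2$ are isomorphisms, the latter at both $x$ and $y$.
\item We have $h^1(U,\cEnd B_{xy})\le8$, and the trace pairing on this group is nondegenerate.
\item We have $\chi(A_x)=1$ and $\chi(B_{xy})=0$.
\end{enumerate}
\end{Cor}

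\begin{proof}
Proposition \ref{prop:harmonic} shows that $h^1(U,A_x)$ is even. So (1) and (2) follow from Propositions \ref{prop:ext} and \ref{prop:harmonic}, together with \eqref{eq:EndB} and $H^1(U,\cO)=0$.

For (3), blow up the singular points and extend $E_x$ by the pullback of $N$ near the exceptional divisor $D_x$. This extends $A_x$ and $B_{xy}$ to vector bundles $\widehat A$ and $\widehat B$. Restricting to $U$ and to $D_x$, we find $c_2(\widehat A)=4\gamma_x$, where $\gamma_x=c_2(X)/12+D_x^2$. By the splitting principle,
\[
\ch\widehat A=3-4\gamma_x+\tfrac43\gamma_x^2,\qquad
\ch\widehat B=(2-\gamma_x+\tfrac1{12}\gamma_x^2)(2-\gamma_y+\tfrac1{12}\gamma_y^2).
\]
We have $c_2(X)^2=828$, and on the blow-up $D_x^4=-1$ and $D_x^2\td_2=-\frac{11}{12}$. So $\gamma_x^2=\frac{19}4$, $\gamma_x\gamma_y=\frac{23}4$ and $\gamma_x\td_2=\frac{29}6$. Riemann--Roch gives $\chi(\widehat A)=-4$ and $\chi(\widehat B)=0$.

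By Section \ref{sec:cone}, the direct images are $A_x$ and $B_{xy}$. The only nonzero higher direct image is $R^1$ of $\widehat A$, of length $h^1(\Sym^2N)=5$.
\end{proof}

\section{The moduli space}\label{sec:moduli}
Let $(X,h)$ be as in Theorem \ref{thm:main}. Choose a very general K\"ahler class $\omega$ in the open set of Section \ref{sec:generic}, and a chain of twistor lines from $X_0$ to $(X,\omega)$. Since $\chi=1$, every point of $\fM$ is Gieseker stable and there is a universal sheaf.

\subsection{The points}
\begin{Lem}\label{lem:JH}
Let $F\in\fM$. The factors of a slope Jordan--H\"older filtration of $F$ are locally free in codimension two. The reflexive hull of the first lies in $\cS(X,\omega)$, and those of the others are trivial. Moreover $H^0(F^{\vee\vee})=0$.
\end{Lem}

\begin{proof}
By Section \ref{sec:generic}, the hulls $B_i$ have $c_1=0$ and are stable for an open set of K\"ahler classes. We have
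\[
\sfc=\sum c_2(B_i)+\sum[Z_j],
\]
where the $Z_j$ are the surfaces, repeated with multiplicity, along which the factors differ from their hulls. Each summand $\gamma$ satisfies $\int\gamma(\omega_I^2-\omega_J^2)\ge0$, by \eqref{eq:ineq} or by Wirtinger's inequality. For $\sfc$ we have equality. So equality holds for every summand and for an open set of K\"ahler classes.

It follows that the quadratic form $\int\gamma\alpha^2$ on $H^2(X)$ is proportional to $q$. Since $H^4(X,\Q)=\Sym^2H^2(X,\Q)$, each $\gamma$ is a nonnegative multiple of $\sfc$. As $\sfc$ is primitive, exactly one summand is nonzero.

A surface of class $\sfc$ would be trianalytic along the whole chain \cite{Ver95}, and $X_0$ contains no such surface. So there are no $Z_j$, one $B_i$ lies in $\cS(X,\omega)$, and the others are flat, hence trivial. Finally, an ideal sheaf with cosupport of codimension at least three has $\ch_2=0$, while $\ch_2(F)h^2<0$. By Gieseker stability it cannot be a subsheaf of $F$. This gives the remaining claims.
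\end{proof}

Let $B$ be $B_{xy}$ or $A_x$, and let $\Lambda\subset H^1(U,B)$ be a subspace of dimension $5-\operatorname{rk}B$. It defines an extension of $\Lambda\otimes\cO$ by $B$ on $U$. Let $F_\Lambda$ be the direct image of this extension under $j\colon U\to X$. It is reflexive, and there is an exact sequence
\begin{equation}\label{eq:FLambda}
0\to B\to F_\Lambda\to\Lambda\otimes\cO_X\xrightarrow{\ \partial\ }R^1j_*B\to R^1j_*F_\Lambda\to0.
\end{equation}
For $B=A_x$, we identify $H^1(U,B)$ with the symplectic space $T$ by the leading term.

\begin{Prop}\label{prop:points}
The points of $\fM$ are the following.
\begin{itemize}
\item $\fM_0$ consists of the rank five bundles in $\cS(X,\omega)$.
\item $\fM_1$ consists of the $F_\Lambda$ with $B=B_{xy}$ and $\Lambda$ any line.
\item $\fM_2$ consists of the $F_\Lambda$ with $B=A_x$ and $\Lambda$ a Lagrangian plane.
\end{itemize}
Theorem \ref{thm:main}(3) holds, and $\fM$ is connected.
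\end{Prop}

\begin{proof}
By Theorem \ref{thm:class}, Corollary \ref{cor:connected} and transport, the rank five members of $\cS(X,\omega)$ are orthogonal vector bundles. They form a connected non-compact space. One of them is $F_0$, so all have Mukai vector $\vv$. Their tangent spaces have dimension at most ten by Proposition \ref{prop:ext}. Hence the ten-dimensional component through $F_0$ is smooth, open and closed, and so it is the whole space.

Let $F\in\fM$, and let $B\in\cS(X,\omega)$ be given by Lemma \ref{lem:JH}. If $B$ has rank five, then $F\subset B$ have the same Mukai vector, so $F=B$. Otherwise $B$ is $B_{xy}$ or $A_x$. Removing a subset of codimension three does not change $H^1$ of a vector bundle, and $H^0(F^{\vee\vee})=0$. So $F^{\vee\vee}=F_\Lambda$ for some $\Lambda$. The Chern characters of $F$ and $F_\Lambda$ agree up to $\ch_3$, so $F_\Lambda/F$ has finite length $\chi(F_\Lambda)-1$. We compute it from \eqref{eq:FLambda} and Corollary \ref{cor:transport}.

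For $B=B_{xy}$ we have $R^1j_*B=\cO_x^{\oplus2}\oplus\cO_y^{\oplus2}$, and the image of $\partial$ has length two. So $\chi(F_\Lambda)=0+3-2=1$.

For $B=A_x$, by \eqref{eq:bott} the image of $\partial$ has length $2+d$, where $d$ is the dimension of the image of $\Lambda\wedge T$ in $\bwed^2T/\C\varpi^{-1}$. The hyperplane $\Lambda\wedge T$ contains $\varpi^{-1}$ exactly when $\Lambda$ is Lagrangian. So $\chi(F_\Lambda)=1+6-(2+d)$ equals $1$ if $\Lambda$ is Lagrangian, and $0$ otherwise.

In both cases $F=F_\Lambda$, and it is on our list. Conversely, every $F_\Lambda$ on the list is slope semistable with Mukai vector $\vv$. A proper saturated subsheaf of slope zero contains $B$, since $H^0(F_\Lambda)=0$. It then has $\ch_2=-\sfc$ and smaller rank, so it does not destabilize.

Clearly $\Hom(F_\Lambda,\cO_X)=\Lambda^\vee$, and $F_\Lambda$ determines $(B,\Lambda)$. The sheaf $R^1j_*F_\Lambda$ is dual to $\cExt^2(F_\Lambda,\cO_X)$. It has length one at both $x$ and $y$ in the first case, and length three at $x$ in the second. So $F_\Lambda$ has the same singular points as $B$.

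For fixed $B$ the length of the image of $\partial$ is constant, so the $F_\Lambda$ form a flat family over $\PP^1$ or $\mathrm{LG}(2,4)$. The set of triples $(F,x,y)$ with $F$ singular at $x\ne y$ is proper over the complement of the diagonal in $X\times X$, and its fibres are irreducible curves. Hence $\fM_1$ is irreducible of dimension nine. In the same way $\fM_2$ is irreducible of dimension seven.

Let $x$ and $y$ collide along a curve in $\fM_1$. By semicontinuity, $\cExt^2(F,\cO_X)$ has length at least two at one point for the limit $F$. So the closure of $\fM_1$ meets $\fM_2$. Since $\fM_0$ is not compact, its closure meets $\fM_1\cup\fM_2$. Thus $\fM$ is connected.
\end{proof}

\subsection{Symplectic form}
Let $\fM^\circ$ be the closure of $\fM_0$, with its reduced structure. On any smooth variety mapping to $\fM$, the formula $\Tr(a\circ b)\in H^2(X,\cO)\cong\C$ defines a holomorphic $2$-form \cite[Chapter 10]{HL}.

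\begin{Lem}\label{lem:codim}
At every point of $\fM^\circ\setminus\fM_2$, the scheme $\fM$ is smooth of dimension ten and the $2$-form is nondegenerate.
\end{Lem}

\begin{proof}
We know this on $\fM_0$. Let $F=F_\Lambda\in\fM^\circ$, with $B=B_{xy}$ and $\Lambda=\C u$. Since $F$ is reflexive, $\Ext^1(F,F)$ injects into $H^1(U,\cEnd F)$. On $U$, the bundle $\cEnd F$ has a filtration with graded pieces $B$, $\cEnd B\oplus\cO$ and $B^\vee\cong B$. The graded pieces of $H^1(U,\cEnd F)$ are therefore subquotients of
\[
H^1(U,B)/\C u,\qquad H^1(U,\cEnd B),\qquad u^\perp\subset H^1(U,B).
\]
Indeed, the identity of $\cO$ maps to $u$, and a class in $H^1(U,B^\vee)$ can only lift if its product with $u$ vanishes in $H^2(U,\cO)$.

By Proposition \ref{prop:harmonic} and Corollary \ref{cor:transport}, these spaces have dimensions $1$, at most $8$, and $1$. As $\dim\fM^\circ=10$, the scheme $\fM$ is smooth at $F$, and these three spaces are the graded pieces of $\Ext^1(F,F)$. The trace form respects the filtration. It pairs the outer pieces perfectly and is nondegenerate on the middle one.
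\end{proof}

\subsection{Smoothness}
The idea of deducing smoothness from smoothness in codimension two, through the relative Ext complex, is due to Bottini \cite{Bot24}. His criterion concerns vector bundles. We use the $4$-form in order to treat arbitrary sheaves.

\begin{Prop}\label{prop:smooth}
Assume that $\fM^\circ$ is birational to a projective \HK manifold of type OG10. Then Theorem \ref{thm:main} holds for $(X,h)$.
\end{Prop}

\begin{proof}
By Lemma \ref{lem:codim}, the normalization of $\fM^\circ$ has a symplectic form on its smooth locus, and this form extends to any resolution. So the normalization has canonical singularities and trivial canonical class. Let $\wt M$ be a crepant $\Q$-factorial terminalization of it \cite{BCHM}. Every minimal model of a projective \HK manifold is a smooth \HK manifold \cite[Section 6]{GLR}. So $\wt M$ is smooth, and it is of type OG10 by \cite{Huy}.

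Let $\nu\colon\wt M\to\fM$ be the natural map. As $\wt M$ is smooth, the Yoneda product is skew-symmetric on Kodaira--Spencer classes. Hence $\Tr(a\circ b\circ c\circ d)$ is a holomorphic $4$-form on $\wt M$, and so a constant multiple of the square of the symplectic form.

At $F_0$, it defines a nondegenerate bilinear form on $\bwed^2T\wt M$, by Theorem \ref{thm:bottini}(1) and Serre duality. Symplectic vector spaces of the same dimension are isomorphic, so it is nondegenerate at every point. Thus at every point the maps
\[
T\wt M\to\Ext^1(F,F),\qquad\bwed^2T\wt M\to\Ext^2(F,F)
\]
are injective. In particular $\nu$ is finite, and $\nu^{-1}(\fM_2)$ has codimension at least three. Outside this set both maps are bijective, by Lemma \ref{lem:codim} and because $\chi(F,F)=\chi(F_0,F_0)$.

Near a point of $\wt M$, represent the relative $\RHom(F,F)$ by a minimal complex $K^\bullet$ of free modules in degrees $0,\dots,4$. The identity, the Kodaira--Spencer classes and their products give a termwise split injection of complexes
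\[
\cO\oplus T\wt M[-1]\oplus\bwed^2T\wt M[-2]\to K^\bullet.
\]
Serre duality gives a termwise surjection $K^\bullet\to\Omega_{\wt M}[-3]\oplus\cO[-4]$. The kernel of the second map modulo the image of the first is a complex of free modules in degrees $1,2,3$. It is exact outside codimension three.

Over a regular local ring of dimension at least three, a three-term complex of free modules with cohomology of finite length is exact. This follows from the acyclicity lemma and the Auslander--Buchsbaum formula. So our complex is exact everywhere, and the two maps above are bijective at every point.

It follows that $\fM$ is smooth of dimension ten along $\fM^\circ$. Hence $\fM^\circ$ is a connected component of $\fM$, isomorphic to $\wt M$. By Proposition \ref{prop:points} it is all of $\fM$.
\end{proof}

\subsection{Deformation type}
Call $(X,h)$ \emph{good} if it satisfies the assumption of Proposition \ref{prop:smooth}. This depends only on the chamber of $h$, because $\fM_0$ does. We may take $h$ primitive. Its \emph{type} is the pair consisting of its square and its divisibility.

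\begin{Lem}\label{lem:type}
Goodness depends only on the type of $h$.
\end{Lem}

\begin{proof}
The moduli space of polarized fourfolds of a given type is irreducible \cite{Apo}, and $h$ is $a(\vv)$-generic on the complement of finitely many Heegner divisors. So it suffices to consider a family of generically polarized fourfolds over a smooth connected curve, with one good fibre. Let $\mathcal M$ be the relative moduli space. It is projective over the curve, and all its fibres have dimension ten.

Some component $\mathcal M'$ of dimension eleven dominates the curve. It contains the good fibre of $\mathcal M$, which is smooth and irreducible by Proposition \ref{prop:smooth}. Comparing with the tangent spaces, we see that $\mathcal M$ is smooth over the curve along this fibre. So the general fibre is a \HK manifold of type OG10.

Every fibre of $\mathcal M'$ has pure dimension ten, so it is supported on the corresponding $\fM^\circ$, with multiplicity one. This variety is not uniruled, since its resolutions carry a nonzero canonical form. By \cite[Theorem 0.3]{KLSV}, a projective degeneration of \HK manifolds with a non-uniruled component in the special fibre is, after a finite base change, bimeromorphic to a smooth family with projective \HK fibres. A non-uniruled divisor is not contracted by a bimeromorphic map to a smooth family. So $\fM^\circ$ is birational to the new special fibre, which is of type OG10.
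\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
One type is good by Theorem \ref{thm:bottini}(2). We connect all the types through lattices without walls, as in \cite[Section 4]{OG22}.

Let $u_1,v_1$ and $u_2,v_2$ be standard bases of two orthogonal hyperbolic planes in the $\mathrm{K3}^{[2]}$ lattice, orthogonal to $\delta$. Every type is represented by $h=u_1+nv_1$, of divisibility one, or by $h=2(u_1+nv_1)+\delta$, of divisibility two. Put $f=dv_1+u_2$ with $d>0$. Then $f$ is isotropic and $\Z h\oplus\Z f$ is primitive. We have
\[
q(xh+yf)=x\big(xq(h)+2yq(h,f)\big).
\]
If this is negative, one of the two factors has absolute value at least $d/q(h)$. So for large $d$ there is no class with $-625\le q<0$.

By surjectivity of the period map, there is a fourfold with this N\'eron--Severi lattice. It has no classes of square $-2$ or $-10$, so its ample cone is the positive cone \cite{HT}, and this cone is a single chamber. By Lemma \ref{lem:type}, the type of $h$ is good if and only if that of $h+kf$ is, for any $k\ge0$.

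If $h$ has divisibility two, then $h+f$ has divisibility one. If $h=u_1+nv_1$, then $h+kf$ has divisibility one and square $2(n+kd)$. Given $n$ and $n'$, choose $d$ and $d'$ large and coprime. The equation $n+kd=n'+k'd'$ then has a solution in positive integers. Hence all types are good, and the theorem follows from Proposition \ref{prop:smooth}.
\end{proof}

\begin{Rem}
The conjecture in \cite[Section 7.1]{Bot22} is stated for a twist of $F_0$ by a line bundle. In Lemma \ref{lem:JH} and Proposition \ref{prop:points}, Gieseker stability was decided by comparing $\ch_2$ for sheaves with $c_1=0$. Twisting does not affect this comparison, so the moduli space is the same. The conjecture also asserts that a certain $2$-form $\alpha_\eta$ is symplectic. This form is holomorphic and nonzero by \cite[Section 7]{Bot22}, so it is symplectic by Theorem \ref{thm:main}(1).
\end{Rem}

\begin{thebibliography}{99}

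\bibitem{Add} N.~Addington, \emph{New derived symmetries of some hyperk\"ahler varieties}, Algebr. Geom. \textbf{3} (2016).

\bibitem{Apo} A.~Apostolov, \emph{Moduli spaces of polarized irreducible symplectic manifolds are not necessarily connected}, Ann. Inst. Fourier \textbf{64} (2014).

\bibitem{BS} S.~Bando and Y.-T.~Siu, \emph{Stable sheaves and Einstein--Hermitian metrics}, in Geometry and Analysis on Complex Manifolds, World Scientific, 1994.

\bibitem{Beck} T.~Beckmann, \emph{Atomic objects on hyper-K\"ahler manifolds}, arXiv:2202.01184.

\bibitem{BBMVZ} N.~Bignami, L.~Buelli, I.~Mac\'ias Tarr\'io, R.~Vacca and V.~Zuliani, \emph{On moduli spaces of vector bundles on $K3^{[n]}$-type IHS manifolds}, arXiv:2606.23622.

\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

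\bibitem{Bot22} A.~Bottini, \emph{Towards a modular construction of OG10}, Compos. Math. \textbf{160} (2024); arXiv:2211.09033.

\bibitem{Bot24} A.~Bottini, \emph{O'Grady's tenfolds from stable bundles on hyper-K\"ahler fourfolds}, arXiv:2411.18528.

\bibitem{CS0} X.~Chen and S.~Sun, \emph{Algebraic tangent cones of reflexive sheaves}, Int. Math. Res. Not. (2020); arXiv:1808.02172.

\bibitem{CS} X.~Chen and S.~Sun, \emph{Reflexive sheaves, Hermitian--Yang--Mills connections, and tangent cones}, Invent. Math. \textbf{225} (2021); arXiv:1912.09561.

\bibitem{GLR} D.~Greb, C.~Lehn and S.~Rollenske, \emph{Lagrangian fibrations on hyperk\"ahler manifolds: on a question of Beauville}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{46} (2013).

\bibitem{GL} H.~Guo and Z.~Liu, \emph{Atomic sheaves on hyper-K\"ahler manifolds via Bridgeland moduli spaces}, arXiv:2406.19361.

\bibitem{HT} B.~Hassett and Y.~Tschinkel, \emph{Moving and ample cones of holomorphic symplectic fourfolds}, Geom. Funct. Anal. \textbf{19} (2009).

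\bibitem{Huy} D.~Huybrechts, \emph{Compact hyperk\"ahler manifolds: basic results}, Invent. Math. \textbf{135} (1999).

\bibitem{HL} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem{KLS} D.~Kaledin, M.~Lehn and C.~Sorger, \emph{Singular symplectic moduli spaces}, Invent. Math. \textbf{164} (2006).

\bibitem{Kaup} L.~Kaup, \emph{Eine K\"unnethformel f\"ur Fr\'echetgarben}, Math. Z. \textbf{97} (1967).

\bibitem{Kob} S.~Kobayashi, \emph{Simple vector bundles over symplectic K\"ahler manifolds}, Proc. Japan Acad. Ser. A \textbf{62} (1986).

\bibitem{KLSV} J.~Koll\'ar, R.~Laza, G.~Sacc\`a and C.~Voisin, \emph{Remarks on degenerations of hyper-K\"ahler manifolds}, Ann. Inst. Fourier \textbf{68} (2018); arXiv:1704.02731.

\bibitem{Krug} A.~Krug, \emph{Remarks on the derived McKay correspondence for Hilbert schemes of points and tautological bundles}, Math. Ann. \textbf{371} (2018).

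\bibitem{LS} M.~Lehn and C.~Sorger, \emph{La singularit\'e de O'Grady}, J. Algebraic Geom. \textbf{15} (2006).

\bibitem{Mar20} E.~Markman, \emph{The Beauville--Bogomolov class as a characteristic class}, J. Algebraic Geom. \textbf{29} (2020).

\bibitem{Mar24} E.~Markman, \emph{Stable vector bundles on a hyper-K\"ahler manifold with a rank 1 obstruction map are modular}, Kyoto J. Math. \textbf{64} (2024).

\bibitem{MM} E.~Markman and S.~Mehrotra, \emph{Integral transforms and deformations of K3 surfaces}, arXiv:1507.03108.

\bibitem{MMV} E.~Markman, S.~Mehrotra and M.~Verbitsky, \emph{Rigid hyperholomorphic sheaves remain rigid along twistor deformations of the underlying hyperk\"ahler manifold}, Eur. J. Math. \textbf{5} (2019).

\bibitem{Nam} Y.~Namikawa, \emph{A note on symplectic singularities}, arXiv:math/0101028.

\bibitem{OG99} K.~O'Grady, \emph{Desingularized moduli spaces of sheaves on a K3}, J. Reine Angew. Math. \textbf{512} (1999).

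\bibitem{OG22} K.~O'Grady, \emph{Modular sheaves on hyperk\"ahler varieties}, Algebr. Geom. \textbf{9} (2022).

\bibitem{OG26} K.~O'Grady, \emph{HK manifolds of Type $K3^{[a^2+1]}$ as moduli spaces of projective bundles on HK manifolds of Type $K3^{[2]}$}, arXiv:2606.03775.

\bibitem{OSS} C.~Okonek, M.~Schneider and H.~Spindler, \emph{Vector bundles on complex projective spaces}, Birkh\"auser, 1980.

\bibitem{PR} A.~Perego and A.~Rapagnetta, \emph{The second integral cohomology of moduli spaces of sheaves on K3 and Abelian surfaces}, arXiv:2012.10649.

\bibitem{Popa} M.~Popa, \emph{Dimension estimates for Hilbert schemes and effective base point freeness on moduli spaces of vector bundles on curves}, Duke Math. J. \textbf{107} (2001).

\bibitem{Ver95} M.~Verbitsky, \emph{Tri-analytic subvarieties of hyperkaehler manifolds}, Geom. Funct. Anal. \textbf{5} (1995).

\bibitem{Ver96} M.~Verbitsky, \emph{Hyperholomorphic bundles over a hyper-K\"ahler manifold}, J. Algebraic Geom. \textbf{5} (1996).

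\bibitem{Ver99} M.~Verbitsky, \emph{Hyperholomorphic sheaves and new examples of hyperk\"ahler manifolds}, in D.~Kaledin and M.~Verbitsky, Hyperk\"ahler manifolds, International Press, 1999.

\end{thebibliography}

\end{document}
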